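\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CI}{\mathbf C}
\newcommand{\CT}{\mathcal C}
\newcommand{\AD}{\mathcal A(D)}
\newcommand{\dd}{\mathsf d}
\newcommand{\n}{\mathbf n}
\newcommand{\TC}{T^{\C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title[The Cauchy-Leray integral on $C^1$ domains]{The Cauchy-Leray integral on $C^1$ domains: a necessary and sufficient condition for $L^p$-regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

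\begin{abstract}
We determine the bounded $\C$-linearly convex domains of class $C^1$ in $\C^n$ whose Cauchy-Leray transform is bounded on $L^p$, $1<p<\infty$, and the boundary measures for which this happens. The condition on the domain is a symmetry property of its complex tangent hyperplanes. It is equivalent to an Ahlfors growth condition on the Leray-Levi measure.
\end{abstract}
\maketitle

\section{Introduction}

Lanzani and Stein \cite{LS1} proved that the Cauchy-Leray transform of a bounded domain $D\subset\C^n$ is bounded on $L^p(bD)$, $1<p<\infty$, when $D$ is of class $C^{1,1}$ and strongly $\C$-linearly convex. The aim of this paper is to replace these two hypotheses by one condition that is both necessary and sufficient. We assume only what is needed to write down the kernel: the boundary is $C^1$, and its complex tangent hyperplanes do not meet the domain. We first recall the background.

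\subsection{Situation for $n=1$}
Calder\'on \cite{Cal} and Coifman, McIntosh and Meyer \cite{CMM} established the $L^p$-boundedness of the Cauchy integral on Lipschitz curves. David \cite{Dav} then found the exact condition: the Cauchy integral of a rectifiable curve is bounded if and only if the length of the curve inside any disc of radius $r$ is $O(r)$.

\subsection{Situation for $n>1$}
Let $\rho$ be a defining function of $D$, let $\langle a,v\rangle=\sum a_jv_j$, and for $w\in bD$ put
\[
\nu(w)=\frac{\partial\rho(w)}{|\partial\rho(w)|},\qquad \Delta(w,z)=\langle\nu(w),w-z\rangle .
\]
Thus $|\Delta(w,z)|$ is the distance from $z$ to the complex tangent hyperplane $H_w$. We call $D$ \emph{$\C$-linearly convex} if no $H_w$ meets $D$. The \emph{Cauchy-Leray integral} is then
\begin{equation}\label{E:CI}
\CI f(z)=\int_{bD}\frac{f(w)\,d\lambda(w)}{\Delta(w,z)^n},\qquad z\in D,
\end{equation}
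where $\lambda$ is the \emph{Leray-Levi measure}, given on a smooth boundary by the form $(2\pi i)^{-n}|\partial\rho|^{-n}\partial\rho\wedge(\bar\partial\partial\rho)^{n-1}$. The boundary value of $\CI f$ is the \emph{Cauchy-Leray transform} $\CT f$.

The theorem of \cite{LS1} assumes that $\nu$ is Lipschitz and that $|\Delta(w,z)|\ge c|w-z|^2$. In that case $\lambda$ is comparable to the surface measure $\sigma$. See also \cite{Rot}, and \cite{DLLWW} for commutators. Examples in \cite{BL,LS2,LS3} show that neither hypothesis can simply be dropped.

Neither hypothesis is necessary, however. Hansson \cite{Han} proved boundedness with respect to $\lambda$ on the ellipsoids $\sum|z_j|^{2m_j}<1$. Barrett and Lanzani \cite{BL} proved $L^2$-boundedness on a class of convex Reinhardt domains in $\C^2$, some of which are weakly convex or less than $C^2$. Chatterjee \cite{Cha} enlarged that class and gave a necessary curvature condition, leaving a gap between the two. Barrett and Edholm \cite{BE} determined, within a family of measures, those for which $L^2$-boundedness holds on the hypersurfaces $\Im z_2=|z_1|^\gamma$. All these positive results concern special domains with rotational symmetry.

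\subsection{When $D$ is of class $C^1$: main result}
We show that $\lambda$ exists on every bounded $\C$-linearly convex domain of class $C^1$. We call such a domain \emph{quasi-symmetric} if there is $\kappa\geq 1$ with
\begin{equation}\label{Q}\tag{Q}
\dist(z,H_w)\le\kappa\,\dist(w,H_z)\qquad\text{for all }w,z\in bD .
\end{equation}
The main result, stated in full in Section \ref{S:main}, is the following.

\medskip
\emph{The Cauchy-Leray transform is bounded on $L^p(\lambda)$, for one or for all $1<p<\infty$, if and only if $D$ is quasi-symmetric. This is also equivalent to the growth condition}
\begin{equation}\label{G}\tag{G}
\lambda\{w\in bD:|\Delta(w,z)|<r\}\le Cr^n\qquad\text{for all }z\in bD,\ r>0 .
\end{equation}
\emph{When \eqref{Q} holds, the transform is bounded on $L^p(\omega)$ exactly when $\omega$ is an $A_p$ weight with respect to $\lambda$. When \eqref{Q} fails, it is unbounded for every finite measure $\omega$ such that \eqref{E:CI} is defined on $L^p(\omega)$.}
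\medskip

Condition \eqref{G} is the counterpart of David's condition. Condition \eqref{Q} appears in \cite[\S3.3]{LS1} as one consequence of the hypotheses made there, so the theorem of \cite{LS1} is a special case.

\subsection{Some elements of the proof}
The measure $\lambda$ is constructed by adapting to a hypersurface the inductive argument of Chern, Levine and Nirenberg \cite{CLN} and of Bedford and Taylor \cite{BT}.

For sufficiency we keep the plan of \cite{LS1}, and treat $\CT$ as a singular integral on a space of homogeneous type. There are no bounds on second derivatives, so the triangle inequality, the regularity of the kernel and the measure of balls must all be extracted from \eqref{Q}. Cancellation comes from the reproducing formula, and we conclude with Christ's local $T(b)$ theorem \cite{Chr}.

For necessity we test against holomorphic peak functions. The resulting inequality forbids large real two-dimensional discs at a constant depth in $D$, whatever the measure. If \eqref{Q} fails, rescaling produces such discs. Rescaling was applied to two examples in \cite{LS2}; for its use on convex and $\C$-convex domains see \cite{Fr,Zi}.

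\subsection{Further remarks}
For $C^\infty$ domains we show that \eqref{Q} also characterizes boundedness on $L^p(\sigma)$. If $D$ is $C^{1,1}$ and $\lambda\approx\sigma$, we show that strong $\C$-linear convexity is necessary. We give quasi-symmetric domains that are not $C^{1,1}$ near any boundary point, and we close the gap left in \cite{Cha}. Boundaries with corners are not considered.

The geometry in Section \ref{S:geom} has relatives. One is the engulfing property of sections of convex functions \cite{CG}, and in particular the theory of convex functions with quasiconformal gradient \cite{KM}. Another is the notion of strict type in \cite{BCD}.

\subsection{Organization of the paper}
Section \ref{S:prelim} collects facts valid on all $\C$-linearly convex $C^1$ domains, and Section \ref{S:measure} constructs $\lambda$. Section \ref{S:geom} develops the consequences of \eqref{Q}. Section \ref{S:main} states the main theorems and proves the kernel estimates and cancellation conditions. Sufficiency is proved in Section \ref{S:suff} and necessity in Section \ref{S:nec}. Applications are in Section \ref{S:further}.

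\section{Properties of $\C$-linearly convex domains of class $C^1$}\label{S:prelim}

From now on $n\ge2$, and $D\subset\C^n$ is a bounded $\C$-linearly convex domain of class $C^1$. Such a domain is $\C$-convex, and we use three consequences of this; see \cite[\S\S2.3--2.5]{APS}. The intersection of $D$ with a complex line is connected. The image of $D$ under a complex affine function is simply connected. The boundary $bD$ is connected.

We write $\AD$ for the functions holomorphic in $D$ and continuous on $\overline D$. Constants in $\lesssim$ and $\approx$ may depend on $D$, but not on the points and radii involved.

\subsection{The inner normal}
Let $\n_w=-\overline{\nu(w)}$ be the inner unit normal and $\TC_w=H_w-w$. Put
\[
\dd(w,z)=|\Delta(w,z)|,\qquad \delta(y)=\dist(y,bD),\qquad x_r=x+r\n_x\quad(x\in bD).
\]
A complex hyperplane that contains $w\in bD$ and misses $D$ must be $H_w$. For $y\in D$ we have $\delta(y)=\min_w\dd(w,y)$. Since $D$ is $C^1$, there is $r_0>0$ such that $x_r\in D$ and $\delta(x_r)\ge r/2$ for $0<r\le r_0$. As $|\dd(w,x_r)-\dd(w,x)|\le r$, it follows that
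\begin{equation}\label{E:shift}
\dd(w,x_r)\le\dd(w,x)+r\le5\,\dd(w,x_r),\qquad w,x\in bD,\quad 0<r\le r_0 .
\end{equation}

\begin{lemma}\label{L:cone}
For each $\eta>0$ there is $r_\eta>0$ such that $\Re\Delta(w,z)\ge-\eta|\Delta(w,z)|$ whenever $w\in bD$, $z\in\overline D$ and $|z-w|\le r_\eta$.
\end{lemma}

\begin{proof}
Otherwise $\zeta=-\Delta(w,z)$ satisfies $\Re\zeta>\eta|\zeta|$ and $|\zeta|\le r_\eta$. If $r_\eta$ is small, the uniform continuity of $\nabla\rho$ shows that $\rho$ is strictly decreasing in the direction $\zeta\n_w$ within distance $2r_\eta$ of $w$. Hence $z+\zeta\n_w\in D$. But this point lies on $H_w$.
\end{proof}

\subsection{Two families of norms}
For $y\in D$, $x\in bD$ and $r>0$ define
\[
N_y(v)=\max_{w\in bD}\frac{|\langle\nu(w),v\rangle|}{\dd(w,y)},\qquad
\|v\|_{x,r}=\max_{w\in bD}\frac{|\langle\nu(w),v\rangle|}{\dd(w,x)+r}.
\]
By \eqref{E:shift}, $\|v\|_{x,r}\approx N_{x_r}(v)$ for $r\le r_0$. Also
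\begin{equation}\label{E:mono}
\|v\|_{x,R}\le\|v\|_{x,r}\le\frac Rr\|v\|_{x,R}\quad(r\le R),\qquad \frac{|v|}{1+r}\lesssim\|v\|_{x,r}\le\frac{|v|}r .
\end{equation}

\begin{lemma}\label{L:disc}
Let $v\ne0$. The largest disc $\{y+\zeta v:|\zeta|<\tau\}$ contained in $D$ has $\tau=1/N_y(v)$. There is a point $w=y+\zeta v\in bD$ with $|\zeta|=\tau$, and the maximum defining $N_y(v)$ is attained at $w$.
\end{lemma}

\begin{proof}
The open disc of radius $1/N_y(v)$ meets no $H_w$. So it misses $bD$, and therefore lies in $D$. Its closure meets some $H_{w'}$, necessarily at a point $w=y+\zeta v\in bD$. Finally $\Delta(w,y)=\zeta\langle\nu(w),v\rangle$.
\end{proof}

Among the covectors $\nu(w)/\Delta(w,y)$, $w\in bD$, choose $\eta_1,\dots,\eta_n$ with determinant of maximal modulus, and let $e_1,\dots,e_n$ be the dual basis. Cramer's rule gives $N_y(e_j)=1$. Hence
\begin{equation}\label{E:auer}
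\max_j|\langle\eta_j,v\rangle|\le N_y(v)\le\sum_j|\langle\eta_j,v\rangle| .
\end{equation}

\subsection{Peak functions}
The next lemma combines one-dimensional projections, as used in \cite{NPZ}, with Koebe's square root.

\begin{lemma}\label{L:peak}
For each $y\in D$ there is $F_y\in\AD$ with $F_y(y)=1$ and
\[
|F_y(z)|\le C_n\big(1+N_y(z-y)\big)^{-1/2},\qquad z\in\overline D .
\]
\end{lemma}

\begin{proof}
Let $\ell_j(z)=1-\langle\eta_j,z-y\rangle$. The set $\ell_j(D)$ is simply connected and omits $0$. By Lemma \ref{L:disc} with $v=e_j$, it contains the disc $|\zeta-1|<1$. Take the branch of the square root on $\ell_j(D)$ with $\sqrt1=1$. Its range contains the disc $|h-1|<1/3$, and it never contains both $h$ and $-h$. So $h_j=\sqrt{\ell_j}$ satisfies $|1+h_j|\ge1/3$, whence
\[
|1+h_j(z)|\gtrsim\big(1+|\langle\eta_j,z-y\rangle|\big)^{1/2}.
\]
Each boundary point has small neighborhoods whose intersection with $D$ is connected, so $h_j$ extends continuously to $\overline D$. By \eqref{E:auer}, $F_y=\prod_j2/(1+h_j)$ has the required properties.
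\end{proof}

\section{The Leray-Levi measure and the Cauchy-Leray integral}\label{S:measure}

\subsection{An a priori estimate}
Let $\zeta=(\zeta',\zeta_n)$ be any complex affine coordinates. Put $t=\Re\zeta_n$ and $Q_T=\{(\zeta',t):|\zeta_j|<T\ (j<n),\ |t|<T\}$. Consider a graph $\Im\zeta_n=\varphi(\zeta',t)$ over $Q_{2T}$ with
\begin{equation}\label{E:graph}
|\varphi_t|\le\frac1{2n},\qquad|\nabla\varphi|\le M .
\end{equation}
Let $\varrho=\varphi-\Im\zeta_n$, $\varrho_j=\partial\varrho/\partial\zeta_j$ and $g_j=\varrho_j/\varrho_n$. Note that $\varrho_n=(\varphi_t+i)/2$. We identify forms on the graph with forms on $Q_{2T}$. When $\varphi$ is smooth and $I=\{i_1<\dots<i_m\}\subset\{1,\dots,n-1\}$, set
\[
S_I=dg_{i_1}\wedge\dots\wedge dg_{i_m}\wedge d\zeta,\qquad d\zeta=d\zeta_1\wedge\dots\wedge d\zeta_n .
\]
These forms are closed, and
\begin{equation}\label{E:rec}
S_\emptyset=d\zeta,\qquad S_I=d\big(g_{i_1}S_{I\setminus\{i_1\}}\big).
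\end{equation}

\begin{lemma}\label{L:CLN}
Suppose $\varphi$ is smooth, \eqref{E:graph} holds, and $\{\varrho<0\}$ is pseudoconvex along the graph. Then the coefficients of each $S_I$ have $L^1(Q_T)$ norm at most $C(n,T,M)$.
\end{lemma}

\begin{proof}
The fields $Z_j=\partial/\partial\zeta_j-g_j\,\partial/\partial\zeta_n$, $j<n$, span the complex tangent space. Let $L_{jl}$ be the Levi matrix of $\varrho$ in this basis; it is positive semi-definite. Direct differentiation gives $\overline Z_lg_j=L_{jl}/\varrho_n$. On the graph, $dg_j\equiv\sum_{l<n}(\overline Z_lg_j)\,d\bar\zeta_l$ modulo $d\zeta_1,\dots,d\zeta_n$. Therefore
\[
S_I=\varrho_n^{-m}\sum_{|J|=m}\det(L_{IJ})\,d\bar\zeta_J\wedge d\zeta .
\]
Since $|\det L_{IJ}|^2\le\det L_{II}\det L_{JJ}$, it is enough to estimate the principal minors. Let $I^c=\{1,\dots,n-1\}\setminus I$, and let $dV$ be Lebesgue measure on $Q_{2T}$. Then
\[
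S_I\wedge d\bar\zeta_{I^c}=c_I\,\varrho_n^{-m}(1+i\varphi_t)\det(L_{II})\,dV,\qquad c_I\ne0 .
\]
By \eqref{E:graph}, the argument of $\varrho_n^{-m}(1+i\varphi_t)$ stays within $1/2$ of a constant. So for a cutoff $\chi\ge0$, \eqref{E:rec} and Stokes' theorem give
\[
\int\chi\det(L_{II})\,dV\le C\Big|\int\chi\,S_I\wedge d\bar\zeta_{I^c}\Big|
=C\Big|\int g_{i_1}\,d\chi\wedge S_{I\setminus\{i_1\}}\wedge d\bar\zeta_{I^c}\Big| .
\]
Induction on $m$, with nested boxes between $Q_T$ and $Q_{2T}$, completes the proof.
\end{proof}

\subsection{Construction of $\lambda$}
The function $u=-\log\delta=\max_w(-\log|\Delta(w,\cdot)|)$ is plurisubharmonic in $D$. At almost every $y$ we have $\nabla\delta(y)=\n_w$, where $w$ is a nearest boundary point. Let $u_k$ be the mollification of $u$ at scale $k^{-2}$.

In the layer $1/(2k)\le\delta\le2/k$ we have $u_k-u=O(1/k)$. There $-\nabla u_k$ is an average of positive multiples of inner normals at nearby boundary points. Hence for large $k$ the set $\Gamma_k$ of points of this layer where $u_k=\log k$ is a smooth hypersurface, and it bounds a pseudoconvex open set $D_k\Subset D$. The $D_k$ exhaust $D$. Wherever $bD$ is a graph $\varphi$, the $\Gamma_k$ are graphs $\varphi_k$ that converge to $\varphi$ locally in $C^1$. Let $\nu_k$ and $\lambda_k\ge0$ be the unit conormal and the Leray-Levi measure of $\Gamma_k$.

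\begin{proposition}\label{P:lambda}
The $\lambda_k$ converge weakly to a finite positive measure $\lambda$ on $bD$, with the following properties.
\begin{enumerate}[\upshape(a)]
\item $\CI F=F$ in $D$ for every $F\in\AD$.
\item Suppose that a piece of $bD$ is a graph over a neighborhood of $\overline{Q_{2T}}$, with $D$ on its upper side, $|\varphi_t|\le1/(4n)$ and $|\nabla\varphi|\le M$. Suppose also that $|\partial w/\partial\zeta_n|=r$, where $w$ denotes the original coordinates. Then the graph over $Q_T$ has $\lambda$-measure at most $C(n,T,M)\,r^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Work in a chart as in (b); such charts cover $bD$. On $\Gamma_k$ the form $\sum\nu_{k,j}\,dw_j$ equals $a_k\theta_k$, where
\[
\theta_k=d\zeta_n+\sum_{j<n}g_j^k\,d\zeta_j,\qquad a_k=\langle\nu_k,\partial w/\partial\zeta_n\rangle .
\]
Hence
\begin{equation}\label{E:lambdak}
d\lambda_k=(2\pi i)^{-n}a_k^n\,\theta_k\wedge(d\theta_k)^{n-1}=c_n\,a_k^n\,S^k_{\{1,\dots,n-1\}},\qquad|a_k|\le r .
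\end{equation}
The functions $a_k$, $g_j^k$ and the forms $S^k_\emptyset$ converge locally uniformly. Suppose $S^k_{I\setminus\{i_1\}}$ converges weakly as a form with measure coefficients. Then so does $g^k_{i_1}S^k_{I\setminus\{i_1\}}$, and by \eqref{E:rec} $S_I^k$ converges as a current. By Lemma \ref{L:CLN} it converges as a measure. Induction and \eqref{E:lambdak} now give the convergence of $\lambda_k$, and also (b).

For $z\in D$ and large $k$, the function $\langle\nu_k(w),w-z\rangle$ is bounded away from zero on $\Gamma_k$. The Cauchy-Fantappi\`e formula \cite[Ch.~IV]{Ran} gives
\[
F(z)=\int_{\Gamma_k}F(w)\,\langle\nu_k(w),w-z\rangle^{-n}\,d\lambda_k(w).
\]
Letting $k\to\infty$ proves (a).
\end{proof}

The limit is determined by the recursion \eqref{E:rec} on $bD$ itself, so it does not depend on the approximation. When $D$ is $C^{1,1}$ the $g_j$ are Lipschitz, and the recursion produces the wedge products of their almost everywhere derivatives. In that case $|\partial\rho|^n\lambda$ is the measure of \cite{LS1}, and \eqref{E:CI} is the integral studied there.

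\section{Geometry of the boundary of a quasi-symmetric domain}\label{S:geom}

In this section we assume \eqref{Q}, that is, $\dd(w,z)\le\kappa\,\dd(z,w)$ on $bD\times bD$.

\subsection{The quasi-metric $\dd$}
The following lemma is the basis for the rest of the section.

\begin{lemma}\label{L:round}
If $x,z\in bD$ and $\dd(x,z)\le r$, then $\|z-x\|_{x,r}\lesssim1$.
\end{lemma}

\begin{proof}
By \eqref{E:mono} we may assume $r\le r_0$ and $v=z-x\ne0$. We must bound $\tau=1/N_{x_r}(v)$ from below, so suppose $\tau\le1$. Let $w=x_r+\zeta v\in bD$, $|\zeta|=\tau$, be given by Lemma \ref{L:disc}. Then
\[
\Delta(x,w)=r+\zeta\Delta(x,z),\qquad\Delta(z,w)=(1-\zeta)\Delta(z,x)-r\langle\nu(z),\n_x\rangle .
\]
By \eqref{Q} both are $O(r)$. By \eqref{Q} again, so are $\Delta(w,x)$ and $\Delta(w,z)$. Their difference is $\langle\nu(w),v\rangle$. Consequently
\[
r/2\le\dd(w,x_r)=\tau|\langle\nu(w),v\rangle|\lesssim\tau r. \qedhere
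\]
\end{proof}

\begin{proposition}\label{P:metric}
For $w,x,z\in bD$ we have $\dd(w,z)\lesssim\dd(w,x)+\dd(x,z)$. Moreover $\dd(x,z)=0$ only if $x=z$.
\end{proposition}

\begin{proof}
For any $r>\dd(x,z)$,
\[
\dd(w,z)\le\dd(w,x)+|\langle\nu(w),z-x\rangle|\le\dd(w,x)+\|z-x\|_{x,r}\big(\dd(w,x)+r\big),
\]
and Lemma \ref{L:round} gives the first claim.

Suppose that for some tangent hyperplane $H$ the set $Z=H\cap\overline D\subset bD$ has two points. Choose $x,z\in Z$ at maximal distance. Then $H=H_x$, and Lemma \ref{L:round} gives $N_{x_r}(z-x)\lesssim1$ for all small $r$. By Lemma \ref{L:disc}, letting $r\to0$, we get $x-c(z-x)\in Z$ for some $c>0$. This contradicts maximality.
\end{proof}

By compactness, $|x-z|\to0$ uniformly as $\dd(x,z)\to0$, for $x\in bD$ and $z\in\overline D$.

\subsection{Comparison of scales}

\begin{proposition}\label{P:power}
There is $0<\alpha<1$ such that for $x\in bD$, $v\in\TC_x$ and $0<r\le R\le1+\diam D$,
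\begin{equation}\label{E:power}
(R/r)^\alpha\|v\|_{x,R}\lesssim\|v\|_{x,r}\lesssim(R/r)^{1-\alpha}\|v\|_{x,R}.
\end{equation}
\end{proposition}

\begin{proof}
Let $v\neq0$ and write $N(s)=N_{x_s}(v)$. For small $r$ let $w=x_r+\zeta v$ be the point given by Lemma \ref{L:disc}. Then $\dd(x,w)=r$. So $w$ is close to $x$, and $e=-\langle\nu(w),\n_x\rangle$ is close to $1$. Put $a=\Delta(w,x)/e$, so that $\Delta(w,x_s)=e(a+s)$. The point $w$ is a maximizer for $N(r)$ and a competitor for $N(s)$. Hence
\begin{equation}\label{E:compet}
N(s)\ge\frac{|a+r|}{|a+s|}\,N(r),\qquad0<s\le r_0 .
\end{equation}
By \eqref{Q}, $r/\kappa\le|a|\le2\kappa r$. By Lemma \ref{L:cone}, $\Re a\ge-|a|/(8\kappa)$ if $r$ is small. Since $|a|r/(4\kappa)\le\min\{r^2/2,|a|^2/4\}$, we obtain
\[
|a+r|^2\ge|a|^2+r^2-\frac{|a|r}{4\kappa}\ge\Big(1+\frac1{8\kappa^2}\Big)\max\{|a|,r\}^2 .
\]
Fix $A\ge2$ so large that $\theta=(1+1/(8\kappa^2))^{1/2}(1+2\kappa/A)^{-1}>1$. We have $|a+r/A|\le|a|(1+\kappa/A)$ and $|a+Ar|\le Ar(1+2\kappa/A)$. So \eqref{E:compet} yields
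\[
N(r/A)\ge\theta N(r),\qquad N(Ar)\ge\theta A^{-1}N(r)
\]
for all $r$ below a threshold independent of $x$ and $v$. Define $\alpha$ by $A^\alpha=\theta$ and iterate. The remaining scales are handled by \eqref{E:mono}.
\end{proof}

In particular, a vector $v\in\TC_x$ with $\|v\|_{x,r}\lesssim1$ has $|v|\lesssim\|v\|_{x,1}\lesssim r^\alpha$. With Lemma \ref{L:round} this gives
\begin{equation}\label{E:euclid}
\dd(x,z)\le|x-z|\lesssim\dd(x,z)^\alpha,\qquad x,z\in bD .
\end{equation}

\subsection{The measure of balls}
Let $B(x,r)=\{w\in bD:\dd(w,x)<r\}$.

\begin{proposition}\label{P:balls}
We have $\lambda(B(x,r))\approx r^n$ for $x\in bD$ and $0<r\le\diam D$.
\end{proposition}

\begin{proof}
It suffices to treat small $r$. As in \eqref{E:auer}, choose a basis $v_1,\dots,v_{n-1}$ of $\TC_x$ with $\max|\zeta_j|\le\|\sum\zeta_jv_j\|_{x,r}\le\sum|\zeta_j|$. Introduce coordinates by
\begin{equation}\label{E:chart}
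w=x+\sum_{j<n}\zeta_jv_j-ir\zeta_n\n_x .
\end{equation}
Then $\dd(x,w)=r|\zeta_n|$. Since $|v_j|\lesssim r^\alpha$, a fixed box in $(\zeta',t)$ corresponds to a small Euclidean neighborhood of $x$ in the real tangent plane. Over it, $bD$ is a graph $\Im\zeta_n=\varphi(\zeta',t)$ with $|\varphi_t|\le1/(4n)$. By Lemma \ref{L:round}, $B(x,r)$ lies in the graph over $Q_T$ for a fixed $T$.

We claim that $\varphi$ and $\nabla\varphi$ are bounded on $Q_{3T}$, uniformly in $x$ and $r$. Let $v=\sum\zeta_jv_j$ with $|\zeta_j|<3T$. The point $x+v$ is not in $D$. By \eqref{E:power} there is a fixed $A$ with $N_{x_{Ar}}(v)<1$, so $x_{Ar}+v\in D$. Therefore $0\le\varphi(\zeta',0)\le A$, and $\varphi$ is bounded on $Q_{3T}$. It follows that $\dd(w,x)\lesssim r$ on this part of the graph. There we have
\[
|g_j|=\frac{|\langle\nu(w),v_j\rangle|}{r|\langle\nu(w),\n_x\rangle|}\lesssim\frac{\dd(w,x)+r}r\lesssim1 ,
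\]
which proves the claim. Proposition \ref{P:lambda}(b) now gives $\lambda(B(x,r))\lesssim r^n$.

Summing over dyadic annuli, we obtain for each $\gamma>0$
\begin{equation}\label{E:int}
\int_{B(x,r)}\dd(w,x)^{\gamma-n}\,d\lambda(w)\lesssim r^\gamma,\qquad
\int_{B(x,r)^c}\dd(w,x)^{-\gamma-n}\,d\lambda(w)\lesssim r^{-\gamma}.
\end{equation}
For the lower bound let $y=x_r$. Since $N_y(w-y)\ge|\langle\nu(x),w-y\rangle|/r\ge\dd(x,w)/r-1$, Lemma \ref{L:peak} gives $|F_y(w)|\lesssim(1+\dd(w,x)/r)^{-1/2}$. By Proposition \ref{P:lambda}(a), \eqref{E:shift} and \eqref{E:int},
\[
1=|\CI F_y(y)|\lesssim r^{-n}\lambda(B(x,Ar))+A^{-1/2}
\]
for every $A\geq1$. Taking $A$ large finishes the proof.
\end{proof}

Thus $bD$, with the measure $\lambda$ and the symmetrization of $\dd$, is a space of homogeneous type.

\section{Main theorem}\label{S:main}

\subsection{Statement}
Let $1<p<\infty$ and $1/p+1/q=1$. A finite positive Borel measure $\omega$ on $bD$ is \emph{$p$-admissible} if $d\lambda=h\,d\omega$ with $h\in L^q(\omega)$. This says that $L^p(\omega)\subset L^1(\lambda)$, so that \eqref{E:CI} is defined on $L^p(\omega)$; compare \cite{BL}. Let $H^p(\omega)$ be the closure of $\AD$ in $L^p(\omega)$.

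\begin{theorem}\label{T:main}
Let $D\subset\C^n$, $n\ge2$, be a bounded $\C$-linearly convex domain of class $C^1$. The following are equivalent.
\begin{enumerate}[\upshape(i)]
\item $D$ satisfies the quasi-symmetry condition \eqref{Q}.
\item $\lambda$ satisfies the growth condition \eqref{G}.
\item For each H\"older continuous $f$ on $bD$, the function $\CI f$ extends continuously to $\overline D$, and its boundary value satisfies $\|\CT f\|_{L^p(\lambda)}\le C_p\|f\|_{L^p(\lambda)}$ for all $1<p<\infty$.
\item There are $1<p<\infty$, a $p$-admissible measure $\omega$ and a constant $A$ with this property: for each $f\in L^p(\omega)$ there is $g\in H^p(\omega)$ with $\CI g=\CI f$ and $\|g\|_{L^p(\omega)}\le A\|f\|_{L^p(\omega)}$.
\end{enumerate}
\end{theorem}

Statement (iv) is deliberately weak. Suppose that $\omega$ is $p$-admissible, and that $\|\CT f\|_{L^p(\omega)}\le A\|f\|_{L^p(\omega)}$ on some dense subspace of functions whose integrals $\CI f$ extend continuously to $\overline D$. For such $f$ we may take $g=\CT f$, by Proposition \ref{P:lambda}(a), and a passage to the limit gives (iv). In particular (iii) implies (iv).

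Recall that a positive function $u\in L^1(\lambda)$ belongs to $A_p$ if, for all balls $B=B(x,r)$,
\[
\Big(\int_Bu\,d\lambda\Big)\Big(\int_Bu^{1-q}\,d\lambda\Big)^{p-1}\le C\lambda(B)^p .
\]

\begin{theorem}\label{T:weights}
Let $D$ be quasi-symmetric, let $1<p<\infty$, and let $\omega\ne0$ be a finite positive Borel measure on $bD$. The inequality $\|\CT f\|_{L^p(\omega)}\le C\|f\|_{L^p(\omega)}$ holds for all H\"older continuous $f$ if and only if $d\omega=u\,d\lambda$ with $u\in A_p$.
\end{theorem}

Proposition \ref{P:balls} shows that (i) implies (ii). Section \ref{S:suff} proves that (i) implies (iii), and also Theorem \ref{T:weights}. Section \ref{S:nec} proves that each of (ii) and (iv) implies (i). Until the end of Section \ref{S:suff} we assume \eqref{Q}.

\subsection{Kernel estimates}
The function $\Delta$ need not be H\"older continuous in $w$, so we renormalize it. Assume $0\in D$ and put
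\[
\xi(w)=\frac{\nu(w)}{\Delta(w,0)},\qquad\Phi(w,z)=\frac{\Delta(w,z)}{\Delta(w,0)}=1-\langle\xi(w),z\rangle,\qquad\beta(w)=\Delta(w,0)^{-n},
\]
and $d\mu=\beta\,d\lambda$. Then $|\Phi|\approx\dd$, the function $\beta$ is continuous and has no zeros, and
\[
\CI f(z)=\int_{bD}\Phi(w,z)^{-n}f(w)\,d\mu(w).
\]

\begin{lemma}\label{L:holder}
Let $x,x',y\in bD$ with $\dd(x,x')\le r$ and $\dd(x,y)\le R$, where $0<r\le R\le\diam D$. Then
\[
|\Phi(y,x)-\Phi(y,x')|+|\Phi(x,y)-\Phi(x',y)|\lesssim r^\alpha R^{1-\alpha}.
\]
\end{lemma}

\begin{proof}
Since $\langle\xi(x),x\rangle=1$, we can write
\[
x'=(1-\Phi(x,x'))x+v',\qquad y=(1-\Phi(x,y))x+v,\qquad v,v'\in\TC_x .
\]
By Lemma \ref{L:round} and \eqref{E:mono}, $\|v'\|_{x,r}\lesssim1$ and $\|v\|_{x,R}\lesssim1$. Now
\begin{align*}
\Phi(y,x)-\Phi(y,x')&=\langle\xi(y),v'\rangle-\Phi(x,x')\langle\xi(y),x\rangle,\\
\Phi(x,y)-\Phi(x',y)&=\langle\xi(x'),v\rangle-(1-\Phi(x,y))\Phi(x',x).
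\end{align*}
The last term in each line is $O(r)$. The two halves of \eqref{E:power} give
\[
|\langle\xi(y),v'\rangle|\lesssim R\|v'\|_{x,R}\lesssim R(r/R)^\alpha,\qquad
|\langle\xi(x'),v\rangle|\lesssim r\|v\|_{x,r}\lesssim r(R/r)^{1-\alpha}.\qedhere
\]
\end{proof}

Fix a Lipschitz function $0\le\psi\le1$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Define the bounded kernels
\[
K_\epsilon(w,z)=\Phi(w,z)^{-n}\big(1-\psi(|\Phi(w,z)|/\epsilon)\big).
\]
The function $\zeta^{-n}(1-\psi(|\zeta|/\epsilon))$ has gradient $O(|\zeta|^{-n-1})$. So Lemma \ref{L:holder} gives, uniformly in $\epsilon$, the standard estimates
\begin{equation}\label{E:standard}
\begin{gathered}
|K_\epsilon(x,y)|\lesssim\dd(x,y)^{-n},\\
|K_\epsilon(x,y)-K_\epsilon(x',y)|+|K_\epsilon(y,x)-K_\epsilon(y,x')|\lesssim\frac{\dd(x,x')^\alpha}{\dd(x,y)^{n+\alpha}},
\end{gathered}
\end{equation}
the latter when $\dd(x,x')\le c\,\dd(x,y)$.

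\subsection{Cancellation conditions}

\begin{lemma}\label{L:cancel}
Uniformly in $x\in bD$, $r>0$ and $\epsilon>0$,
\[
\Big|\int_{B(x,r)}K_\epsilon(w,x)\,d\mu(w)\Big|+\Big|\int_{B(x,r)}K_\epsilon(x,w)\,d\mu(w)\Big|\lesssim1 .
\]
\end{lemma}

\begin{proof}
Let $G(w)$ denote either $\Phi(w,x)$ or $\Phi(x,w)$. The smooth truncation of $G^{-n}$ differs from its restriction to $B(x,\epsilon)^c$ by a function that is $O(\epsilon^{-n})$ and vanishes outside $B(x,C\epsilon)$. So it suffices to bound $\int_{B(x,r)^c}G^{-n}\,d\mu$ for small $r$. We shall find $G_r$ with
\[
|G_r-G|\lesssim r,\qquad|G_r|\gtrsim r,\qquad\Big|\int G_r^{-n}\,d\mu\Big|\lesssim1 .
\]
This is enough. Indeed, we then have $|G_r|\gtrsim|G|+r$, so that $\int_{B(x,r)}|G_r|^{-n}d\lambda\lesssim1$. Outside $B(x,r)$ we have $|G_r^{-n}-G^{-n}|\lesssim r\,\dd(w,x)^{-n-1}$, whose integral is bounded by \eqref{E:int}.

In the first case take $G_r(w)=\Phi(w,x_r)$. Then $\int G_r^{-n}d\mu=\CI1(x_r)=1$.

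In the second case take $G_r(z)=(\Delta(x,z)+r)/\Delta(x,0)$. We have $|\Delta(x,z)+r|\ge r/2$ for all $z\in\overline D$ when $r$ is small. For otherwise $\dd(x,z)<2r$, so $z$ is close to $x$, while $\Re\Delta(x,z)<-|\Delta(x,z)|/4$; this contradicts Lemma \ref{L:cone}. Therefore $G_r^{-n}\in\AD$, and
\[
\int G_r^{-n}\,d\mu=\CI(G_r^{-n})(0)=G_r(0)^{-n}=O(1).\qedhere
\]
\end{proof}

\section{Proof of the main theorem: sufficiency}\label{S:suff}

\subsection{Application of the local $T(b)$ theorem}
We use the following theorem of Christ \cite[Theorem 10]{Chr}. Let $T$ be an integral operator on a space of homogeneous type with measure $\lambda$, whose kernel is bounded and satisfies the standard estimates. Suppose that for each ball $B$ there is a function $b_B$, supported in $B$, with
\[
\|b_B\|_\infty\le C,\qquad\Big|\int b_B\,d\lambda\Big|\ge c\lambda(B),\qquad\|Tb_B\|_\infty+\|T^tb_B\|_\infty\le C .
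\]
Then $T$ is bounded on $L^2(\lambda)$, with a bound that depends on these constants and on the standard estimates, but not on the supremum of the kernel.

Let $T_\epsilon g(z)=\int K_\epsilon(w,z)g(w)\,d\lambda(w)$. For $B=B(x,r)$ put
\[
b_B=\beta\chi,\qquad\chi(w)=\psi(|\Phi(x,w)|/\tau),\qquad\tau=c\min\{r,1\}.
\]
If $c$ is small, then $\chi$ is supported in $B$ and $|\beta-\beta(x)|\le|\beta(x)|/2$ on its support. Proposition \ref{P:balls} then gives $|\int b_B\,d\lambda|\gtrsim\lambda(B)$. By Lemma \ref{L:holder},
\[
|\chi(w)-\chi(z)|\lesssim(\dd(w,z)/\tau)^\alpha .
\]

Let $A$ be a large constant. If $\dd(z,x)\ge A\tau$, the size estimate gives $|T_\epsilon b_B(z)|\lesssim1$. Otherwise $\chi$ is supported in a ball $B'=B(z,A'\tau)$, and
\[
T_\epsilon b_B(z)=\int_{B'}K_\epsilon(w,z)(\chi(w)-\chi(z))\,d\mu(w)+\chi(z)\int_{B'}K_\epsilon(w,z)\,d\mu(w).
\]
This is bounded, by \eqref{E:int} and Lemma \ref{L:cancel}. The same argument applies to $T_\epsilon^t$.

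Hence the $T_\epsilon$ are uniformly bounded on $L^2(\lambda)$. An $L^2$-bounded operator with standard kernel on a space of homogeneous type is bounded on $L^p(u\,d\lambda)$ for $1<p<\infty$ and $u\in A_p$; see \cite{CW,AV}. The bounds so obtained for $T_\epsilon$ are uniform in $\epsilon$.

\subsection{The Cauchy-Leray transform}
Let $f$ be H\"older continuous. By \eqref{E:euclid}, $|f(w)-f(x)|\lesssim\dd(w,x)^\gamma$ for some $0<\gamma<1$. Define
\begin{equation}\label{E:CT}
\CT f(x)=f(x)+\int_{bD}\Phi(w,x)^{-n}\big(f(w)-f(x)\big)\,d\mu(w).
\end{equation}
Using $\CI1=1$, \eqref{E:shift} and \eqref{E:int}, we get
\[
|\CI f(x_r)-\CT f(x)|\lesssim\int_{B(x,r)}\dd(w,x)^{\gamma-n}d\lambda+r\int_{B(x,r)^c}\dd(w,x)^{\gamma-n-1}d\lambda\lesssim r^\gamma .
\]
So $\CT f$ is a uniform limit of continuous functions. Every $y\in D$ near $bD$ has the form $x_r$ with $r=\delta(y)$. Hence $\CT f$ extends $\CI f$ continuously to $\overline D$.

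By dominated convergence,
\[
\CT f=f+\lim_{\epsilon\to0}\big(T_\epsilon(\beta f)-f\,T_\epsilon\beta\big)
\]
pointwise, and $\|T_\epsilon\beta\|_\infty\lesssim1$ by Lemma \ref{L:cancel}. Fatou's lemma gives
\[
\|\CT f\|_{L^p(u\,d\lambda)}\le C\|f\|_{L^p(u\,d\lambda)},\qquad u\in A_p .
\]
This proves that (i) implies (iii), and one half of Theorem \ref{T:weights}.

\subsection{The other half of Theorem \ref{T:weights}}\label{SS:Ap}
This part follows the usual argument for non-degenerate kernels. We first show that
\begin{equation}\label{E:test}
\Big(\frac1{\lambda(B)}\int_Bf\,d\lambda\Big)^p\omega(B)\le C\int_Bf^p\,d\omega
\end{equation}
for all balls $B$ and all bounded Borel functions $f\ge0$.

Fix a large $A$, and let $B=B(x,r)$ with $r$ small. Since $bD$ is connected, there is $x'$ with $\dd(x',x)=Ar$. Put $B'=B(x',r)$. By Lemma \ref{L:holder} and the continuity of $\beta$, the kernel $\Delta^{-n}=\beta\Phi^{-n}$ differs on $B\times B'$ from its value at $(x,x')$ by at most half of that value. So \eqref{E:CT} gives $|\CT f|\gtrsim r^{-n}\int f\,d\lambda$ on $B'$ whenever $f\ge0$ is H\"older continuous and supported in $B$. Hence
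\[
\Big(r^{-n}\int_Bf\,d\lambda\Big)^p\omega(B')\lesssim\int_Bf^p\,d\omega .
\]
By approximation in $L^p(\lambda+\omega)$ this holds for bounded Borel $f\ge0$. Exchanging $B$ and $B'$ and taking $f=1$ gives $\omega(B)\lesssim\omega(B')$. This proves \eqref{E:test} for small balls.

In particular $\omega$ is doubling at small scales. Since $bD$ is connected, all balls of a fixed small radius have $\omega$-measure comparable to $\omega(bD)$. A finite covering then gives \eqref{E:test} for large balls.

It remains to note that \eqref{E:test} implies the $A_p$ condition. Write $d\omega=u\,d\lambda+d\omega_s$, with $\omega_s$ carried by a $\lambda$-null set $E$. Taking $f=1_{B\setminus E}$ gives $\omega(B)\lesssim\int_Bu\,d\lambda$. By Vitali's covering lemma and doubling, $\omega(E)\lesssim\int_Ou\,d\lambda$ for every open $O\supset E$. Hence $\omega_s=0$. Finally take $f=(u+\epsilon)^{1-q}$ and let $\epsilon\to0$. \qed

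\section{Proof of the main theorem: necessity}\label{S:nec}

We no longer assume \eqref{Q}.

\subsection{A localization inequality}

\begin{lemma}\label{L:local}
Assume {\upshape(ii)} or {\upshape(iv)}. Then there are a finite positive measure $m\ne0$ on $bD$ and constants $s,R,C>0$ such that, for all $y\in D$,
\begin{equation}\label{E:local}
\int_{bD}\dd(w,y)^{-s}\,dm(w)\le C\int_{\{N_y(w-y)\le R\}}\dd(w,y)^{-s}\,dm(w).
\end{equation}
\end{lemma}

\begin{proof}
It is enough to prove
\begin{equation}\label{E:local2}
\int\dd(w,y)^{-s}\,dm\lesssim\int\big(1+N_y(w-y)\big)^{-1/2}\dd(w,y)^{-s}\,dm ,
\end{equation}
because for large $R$ the region $N_y(w-y)>R$ on the right can be absorbed on the left.

Assume (iv), and write $d\lambda=h\,d\omega$. For $g\in\AD$, and hence for $g\in H^p(\omega)$, we have $\CI g(y)=\CI(F_yg)(y)$. So for every $f\in L^p(\omega)$,
\[
\Big|\int f\,\Delta(\cdot,y)^{-n}h\,d\omega\Big|=|\CI(F_yg)(y)|\le A\|f\|_{L^p(\omega)}\big\|F_y\,\Delta(\cdot,y)^{-n}h\big\|_{L^q(\omega)} .
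\]
Take the supremum over $f$ and use Lemma \ref{L:peak}. This gives \eqref{E:local2} with $s=nq$ and $dm=h^q\,d\omega$.

Assume (ii), and let $x$ be a boundary point nearest to $y$. Then $\dd(w,y)\ge\delta(y)$ and $\dd(w,x)\le2\,\dd(w,y)$. So \eqref{G} gives $\int\dd(w,y)^{-n-1}d\lambda\lesssim1/\delta(y)$. The function
\[
F(z)=\delta(y)^{-1}\langle\nu(x),z-y\rangle F_y(z)^3
\]
satisfies $|F(z)|\lesssim(1+N_y(z-y))^{-1/2}$ and $|\partial F(y)|=1/\delta(y)$. Differentiating the identity $F=\CI F$ at $y$ yields
\[
\frac1{\delta(y)}\le n\int|F(w)|\,\dd(w,y)^{-n-1}\,d\lambda(w).
\]
This gives \eqref{E:local2} with $s=n+1$ and $m=\lambda$.
\end{proof}

\subsection{Flat discs}
By a \emph{flat disc of radius $L$} in $D$ we mean a point $y_*$, a real two-dimensional subspace $V\subset\C^n$ and a norm $\|\cdot\|$ on $\C^n$ such that
\[
y_*+u\in D\quad\text{and}\quad\tfrac13\|\cdot\|\le N_{y_*+u}\le3\|\cdot\|\qquad\text{for all }u\in V,\ \|u\|\le L .
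\]
This notion is invariant under complex affine maps, by Lemma \ref{L:disc}.

\begin{lemma}\label{L:flat}
If \eqref{E:local} holds, there is $L_0$ such that $D$ has no flat disc of radius $L_0$.
\end{lemma}

\begin{proof}
Suppose there is a flat disc of radius $2L$, with $L$ large. Give $V$ a Euclidean norm with $\|u\|\le|u|_V\le2\|u\|$, and let $U_L=\{y_*+u:u\in V,\ |u|_V\le L\}$. Fix $w\in bD$ and write $\ell(y)=\Delta(w,y)$. By the definition of $N_y$,
\begin{equation}\label{E:harnack}
|\ell(y')|\le(1+3|y'-y|_V)\,|\ell(y)|,\qquad y,y'\in U_{2L}.
\end{equation}
Let $E_w=\{y\in U_L:N_y(w-y)\le R\}$. We claim that
\begin{equation}\label{E:gain}
\int_{E_w}|\ell(y)|^{-s}\,dy\le C(R,s)\,L^{-1/2}\int_{U_L}|\ell(y)|^{-s}\,dy ,
\end{equation}
where $dy$ is area measure.

We may assume that $E_w$ contains a point $y_0$. The diameter of $E_w$ is at most $12R$. So by \eqref{E:harnack} the left side of \eqref{E:gain} is at most $C(R,s)|\ell(y_0)|^{-s}$.

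There is a unit vector $e\in V$ with $|\ell(y_0+e)-\ell(y_0)|\le|\ell(y_0)|/L$. For otherwise the real-linear part of $\ell$ would map $V$ onto $\C$, and $\ell$ would vanish within distance $L$ of $y_0$, at a point of $U_{2L}\subset D$. Choose the sign of $e$ so that its inner product with $y_0-y_*$ is at most $0$. Then the segment $\{y_0+te:0\le t\le\sqrt L/2\}$ stays within distance $1/8$ of $U_L$. Its unit neighborhood therefore meets $U_L$ in a set of area at least $c\sqrt L$. On that set $|\ell|\le8|\ell(y_0)|$, by \eqref{E:harnack}. This proves \eqref{E:gain}.

Now integrate \eqref{E:local} over $y\in U_L$, and use Fubini's theorem and \eqref{E:gain}. The quantity $I=\int\!\!\int_{U_L}\dd(w,y)^{-s}dy\,dm(w)$ is positive and finite, and it satisfies $I\le CL^{-1/2}I$. Hence $L$ is bounded.
\end{proof}

\subsection{Rescaling}
In view of Lemmas \ref{L:local} and \ref{L:flat}, the next proposition completes the proof of Theorem \ref{T:main}.

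\begin{proposition}
If $D$ has no flat disc of radius $L_0$, then \eqref{Q} holds.
\end{proposition}

\begin{proof}
Suppose that \eqref{Q} fails. We argue in four steps.

\smallskip
\noindent\emph{Step 1: choice of points and scales.} We first find $x_k\ne z_k$ in $bD$, both tending to a point $x_*$. There are two cases.

Case A: for some tangent hyperplane $H$, the set $Z=H\cap\overline D$ has more than one point. Choose $x_*,z\in Z$ at maximal distance; then $H=H_{x_*}$. Fix $0<\tau<|z-x_*|$. For small $r$, the complex line through $(x_*)_r$ and $z_r$ meets $D$ in a connected set, which therefore has a point at distance $\tau$ from $(x_*)_r$. Letting $r\to0$ gives a point of $Z$ at distance $\tau$ from $x_*$. So there are $z_k\in Z\setminus\{x_*\}$ with $z_k\to x_*$. We put $x_k=x_*$.

Case B: $\dd(x,z)>0$ whenever $x\ne z$. Choose $x_k,z_k$ with $\dd(z_k,x_k)/\dd(x_k,z_k)\to\infty$. Then $\dd(x_k,z_k)\to0$, and along a subsequence both points tend to the same $x_*$.

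In both cases $x_*$ is not the midpoint of a segment in $H_{x_*}\cap\overline D$. It follows that
\begin{equation}\label{E:shrink}
\min_{|v|=1}N_{x_r}(v)\to\infty\qquad\text{as }x\to x_*,\ r\to0 .
\end{equation}
Indeed, otherwise Lemma \ref{L:disc} would give in the limit a disc in $\overline D$ centered at $x_*$. This disc would lie in $H_{x_*}$, because $|\langle\nu(x),v\rangle|\le rN_{x_r}(v)$.

The function $r\mapsto\|z_k-x_k\|_{x_k,r}$ is continuous and tends to $0$ at infinity. In Case A it is unbounded as $r\to0$, by \eqref{E:shrink}. In Case B it is at least $1/2$ at $r=\dd(z_k,x_k)$, as we see by taking $w=z_k$ in its definition. So in both cases there are $r_k>0$ with
\begin{equation}\label{E:choice}
\|z_k-x_k\|_{x_k,r_k}=\tfrac12,\qquad\dd(x_k,z_k)/r_k\to0 .
\end{equation}
By \eqref{E:mono}, $r_k\le2|z_k-x_k|\to0$.

\smallskip
\noindent\emph{Step 2: the limit domain.} Let $y_k=(x_k)_{r_k}$. By \eqref{E:auer} there are complex affine maps $\Psi_k$ with
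\[
\Psi_k(y_k)=0,\qquad|\Psi_k'v|\le N_{y_k}(v)\le n|\Psi_k'v| .
\]
Here and below a prime on an affine map denotes its linear part. By \eqref{E:shrink}, $\Psi_k^{-1}\to x_*$ uniformly on bounded sets. Put $\Omega_k=\Psi_k(D)$ and
\[
\ell_{k,w}(\zeta)=\frac{\Delta(w,\Psi_k^{-1}\zeta)}{\dd(w,y_k)},\qquad E_k=\{\ell_{k,w}:w\in bD\}.
\]
These affine functions satisfy $|\ell(0)|=1$ and $|\ell'|\le n$. Passing to a subsequence, we may assume that $E_k$ converges in the Hausdorff metric to a compact set $E$. Since $N_{y_k}(x_k-y_k)\le2$ and \eqref{E:choice} holds, we may also assume
\[
\Psi_k(x_k)\to a,\qquad\Psi_k(z_k)\to\tilde a\ne a,\qquad\ell_{k,x_k}\to\ell_*\in E .
\]
Then $\ell_*(0)=1$, and $\ell_*(a)=\ell_*(\tilde a)=0$ by \eqref{E:choice}.

Let $\Omega$ be the component containing $0$ of the open set where no $\ell\in E$ vanishes. For $y\in\Omega$ put $N^\Omega_y(v)=\max_{\ell\in E}|\ell'(v)|/|\ell(y)|$. As in Lemma \ref{L:disc}, this is the reciprocal radius of the largest disc in $\Omega$ with center $y$ and direction $v$. We have $N_0^\Omega(v)\ge|v|$.

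A compact connected subset of $\Omega$ containing $0$ misses $b\Omega_k$ for large $k$. Hence every compact subset of $\Omega$ lies in $\Omega_k$ for large $k$. On such a set the norms of $\Omega_k$ converge uniformly to those of $\Omega$.

\smallskip
\noindent\emph{Step 3: $\Omega$ is convex, $\Omega+\R\,ia=\Omega$, and $a,\tilde a\in\overline\Omega$.} Let $c\in b\Omega$. Some $\ell\in E$ vanishes at $c$, so $c$ is a limit of points outside $\Omega_k$. It is also a limit of points inside $\Omega_k$. So there are $w_k\in bD$ with $\Psi_k(w_k)\to c$, and then $w_k\to x_*$. Let $\ell_c$ be a subsequential limit of $\ell_{k,w_k}$. It vanishes at $c$ and is not constant.

Each point of $\Omega\cup\{a,\tilde a\}$ is a limit of points of $\overline{\Omega_k}$, whose preimages under $\Psi_k$ tend to $x_*$. By Lemma \ref{L:cone}, $\Re\ell_c\ge0$ on $\Omega\cup\{a,\tilde a\}$. Moreover
\[
\ell_{k,w_k}'(\Psi_k(x_k))=\frac{r_k\langle\nu(w_k),\n_{x_k}\rangle}{\dd(w_k,y_k)},\qquad\langle\nu(w_k),\n_{x_k}\rangle\to-1 .
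\]
So $\ell_c'(a)$ is real, and $\Re\ell_c$ is invariant under translations by $\R\,ia$.

The interior of $\bigcap_c\{\Re\ell_c\ge0\}$ is convex, contains $\Omega$, and contains no point of $b\Omega$. It therefore equals $\Omega$. The three assertions follow.

\smallskip
\noindent\emph{Step 4: the contradiction.} We claim that
\begin{equation}\label{E:F}
y\pm v\in\Omega\quad\Longrightarrow\quad N_y^\Omega(v+s\,ia)\le2L_0\ \text{ for some }s\in\R .
\end{equation}
If not, the real span $V$ of $v$ and $ia$ is two-dimensional. Every $u=\tau v+s\,ia\in V$ with $N_y^\Omega(u)\le2L_0$ has $|\tau|<1$, so $y+u\in\Omega$ by Step 3. Now let $u\in V$ with $N^\Omega_y(u)\le L_0$. The point $y+u$ is the midpoint of $y$ and $y+2u$, and $y$ is the midpoint of $y+u$ and $y-u$. Convexity therefore gives
\[
\tfrac12N_y^\Omega\le N_{y+u}^\Omega\le2N^\Omega_y .
\]
By Step 2, for large $k$ the domain $\Omega_k$, and hence $D$, has a flat disc of radius $L_0$. This proves \eqref{E:F}.

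Let $G$ be the intersection of $\overline\Omega$ with the complex line through $a$ and $\tilde a$. It is closed and convex, and $\ell_*$ vanishes on it. It is not the whole line, since otherwise $\Omega$ would contain a complex line through $0$.

Suppose $c\pm v\in G$, and apply \eqref{E:F} to $y=(1-\epsilon)c$ and $(1-\epsilon)v$. We have $\ell_*(y)=\epsilon$, $\ell'_*(v)=0$ and $\ell_*'(a)=-1$. So the number $s$ in \eqref{E:F} satisfies $|s|\le2L_0\epsilon$. Letting $\epsilon\to0$, we conclude that
\begin{equation}\label{E:Gdisc}
c\pm v\in G\quad\Longrightarrow\quad c+\zeta v\in G\ \text{ for }|\zeta|\le1/(2L_0).
\end{equation}
Since $a\ne\tilde a$, the set $G$ has interior in the line. So it contains a closed disc, of radius $\tau>0$ say, that touches its relative boundary. Consider the point on the radius through the point of contact, at distance $\epsilon$ from that point. It is the midpoint of a chord of half-length at least $\sqrt{\epsilon\tau}$. Then \eqref{E:Gdisc} gives $\epsilon\ge\sqrt{\epsilon\tau}/(2L_0)$, which is false for small $\epsilon$.
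\end{proof}

\section{Further results}\label{S:further}

\subsection{Surface measure}
Whenever $\sigma$ is $p$-admissible, Theorems \ref{T:main} and \ref{T:weights} show that $\CT$ is bounded on $L^p(\sigma)$ if and only if \eqref{Q} holds and $d\sigma=u\,d\lambda$ with $u\in A_p$. If $D$ is $C^{1,1}$, then $\lambda\lesssim\sigma$, so $\sigma$ is $p$-admissible for every $p$. The criterion simplifies in two cases.

\begin{corollary}
Let $D$ be bounded and $\C$-linearly convex, and let $1<p<\infty$.
\begin{enumerate}[\upshape(a)]
\item If $D$ is of class $C^\infty$, then $\CT$ is bounded on $L^p(\sigma)$ if and only if \eqref{Q} holds.
\item If $D$ is of class $C^{1,1}$ and $\lambda\approx\sigma$, then $\CT$ is bounded on $L^p(\sigma)$ if and only if $D$ is strongly $\C$-linearly convex.
\end{enumerate}
\end{corollary}

\begin{proof}
Boundedness implies \eqref{Q} in both cases. So does strong $\C$-linear convexity of a $C^{1,1}$ domain, because $|\Delta(w,z)+\Delta(z,w)|\lesssim|w-z|^2$. Assume \eqref{Q}, let $r$ be small, and use the chart \eqref{E:chart}. In it $d\sigma\approx J\,dV$, where $J$ is the constant Jacobian of the map $(\zeta',t)\mapsto\sum\zeta_jv_j-irt\n_x$.

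(a) We have $\varphi=r^{-1}\varphi_0(\sum\zeta_jv_j,rt)$, where $\varphi_0$ is smooth, uniformly in $x$. Since $|v_j|\lesssim r^\alpha$, the derivatives of $\varphi$ of a fixed order $N>2+1/\alpha$ are bounded on $Q_{3T}$. So is $\varphi$ itself. By interpolation its second derivatives are bounded. Then \eqref{E:lambdak} gives, on $B=B(x,r)$,
\[
d\lambda/d\sigma\lesssim r^n/J\lesssim\lambda(B)/\sigma(B).
\]
The outer inequality is trivial for large balls. With H\"older's inequality it gives \eqref{E:test} for $\omega=\sigma$. By Section \ref{SS:Ap}, $d\sigma=u\,d\lambda$ with $u\in A_p$.

(b) Only necessity remains. Let $P=\{v\in\TC_x:\|v\|_{x,r}\le1\}$. Proposition \ref{P:lambda}(b) and $\lambda\approx\sigma$ give $r\operatorname{vol}(P)\approx J\lesssim r^n$. The interior ball condition and Lemma \ref{L:disc} show that $P$ contains a ball of radius $c\sqrt r$. Since $P$ is convex and has real dimension $2n-2$, it lies in a ball of radius $C\sqrt r$. By Lemma \ref{L:round}, $|z-x|^2\lesssim\dd(x,z)$ for $z\in bD$. The inequality extends to $z\in D$ by passing to a nearest boundary point, since $\delta(z)\le\dd(x,z)$.
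\end{proof}

\subsection{Domains with no symmetry and little smoothness}
Let $A_1,A_2,\dots$ be complex affine maps from $\C^n$ to Hermitian spaces. Let the exponents $\gamma_k$ lie in a compact subset of $(1,\infty)$, and put
\[
\rho(z)=\sum_k|A_k(z)|^{\gamma_k}-1 .
\]
Assume that the series converges in $C^1_{\rm loc}$ and that $D=\{\rho<0\}$ is nonempty and bounded. Then $D$ is quasi-symmetric.

Indeed, for $\phi(a)=|a|^\gamma$, both $|\nabla\phi(a)-\nabla\phi(a')|\,|a-a'|$ and $\phi(a')-\phi(a)-\nabla\phi(a)\cdot(a'-a)$ are comparable to $(|a|+|a'|)^{\gamma-2}|a-a'|^2$. Summing over $k$ gives, for $w,z\in bD$,
\[
|\langle\partial\rho(w)-\partial\rho(z),w-z\rangle|\lesssim\Re\langle\partial\rho(w),w-z\rangle ,
\]
which implies \eqref{Q}.

This covers $\sum|z_j|^{\gamma_j}<1$ for all real $\gamma_j>1$, in every dimension. It also covers
\[
|z|^2+\sum_k10^{-k}|z_1-a_k|^\gamma<1,
\]
where $1<\gamma<2$ and $\{a_k\}$ is dense in the unit disc. This last domain is not $C^{1,1}$ near any boundary point.

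In contrast, \eqref{Q} fails for $|z_2|^2+|\Re z_1|^{\gamma}+|\Im z_1|^{\gamma'}<1$ when $1<\gamma<\gamma'$. This family includes both domains of \cite{LS2}. To see the failure, take $x=(0,1)$ and $z=(is,(1-s^{\gamma'})^{1/2})$, so that $r=\dd(x,z)\approx s^{\gamma'}$. Lemmas \ref{L:round} and \ref{L:disc} would give $x_r+(cs,0)\in D$, which is false for small $s$.

\subsection{Reinhardt domains in $\C^2$}
Let $D\subset\C^2$ be a bounded convex Reinhardt domain of class $C^1$ that is $C^2$ and strongly convex off the axes. By \cite[\S2]{BL}, the moduli $r_j=|w_j|$ on $bD$ are, off the axes, functions of a parameter $0<s<1$ with
\[
\frac{r_1'}{r_1}=\frac1{s\,\breve p(s)},\qquad\frac{r_2'}{r_2}=-\frac1{(1-s)\,\breve p(s)},\qquad\xi(w)=\Big(\frac s{w_1},\frac{1-s}{w_2}\Big),
\]
where $\breve p>1$ is continuous. Off the axes $d\mu=ds\,d\arg w_1\,d\arg w_2/4\pi^2$. As $\mu$ is positive and has total mass $1$, it does not charge the axes.

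Chatterjee \cite[Theorem 1.4]{Cha} proved $L^2(\lambda)$-boundedness when $\breve p$ extends continuously to a map $[0,1]\to(1,\infty)$. He also proved that boundedness requires
\begin{equation}\label{E:pbound}
c\le1/\breve p\le1-c\qquad\text{for some }c>0 .
\end{equation}
The case of \eqref{E:pbound} without continuity at the endpoints was left open.

\begin{corollary}
If \eqref{E:pbound} holds, then $\CT$ is bounded on $L^p(\lambda)$ for all $1<p<\infty$.
\end{corollary}

\begin{proof}
By continuity it suffices to check \eqref{Q} off the axes. Let $w,z$ have parameters $s,t$. Interchanging the coordinates if necessary, assume $s\le t$. Put $(s_1,s_2)=(s,1-s)$ and $(t_1,t_2)=(t,1-t)$, and write
\[
\Phi(w,z)=1-\sum_ju_je^{i\theta_j},\qquad\Phi(z,w)=1-\sum_jv_je^{-i\theta_j},
\]
where $u_j=s_j|z_j/w_j|$ and $v_j=t_j|w_j/z_j|$. Since $0<1/\breve p<1$, both $u_j$ and $v_j$ lie between $m_j=\min\{s_j,t_j\}$ and $M_j=\max\{s_j,t_j\}$. Also $u_jv_j=s_jt_j$.

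Let $J_j=(s-t)^2/M_j$. Then $0\le s_j+t_j-u_j-v_j\le J_j$, $|u_j-v_j|\le|s-t|$ and $M_j\le2m_j+J_j$. Separating real and imaginary parts, we get
\[
|\Phi(w,z)+\Phi(z,w)|\lesssim\sum_j\big(J_j+m_j(1-\cos\theta_j)\big).
\]
On the other hand, $\Re\Phi(w,z)\ge G+\sum m_j(1-\cos\theta_j)$, where $G=1-u_1-u_2$. The function $G$ vanishes at $t=s$, and by \eqref{E:pbound}
\[
\frac{\partial G}{\partial t}=\frac1{\breve p(t)}\Big(\frac{u_2}{1-t}-\frac{u_1}t\Big)
\ge c\Big(\Big(\frac{1-s}{1-t}\Big)^c-\Big(\frac st\Big)^c\Big)\ge c^2\Big(\frac{t-s}{1-s}+\frac{t-s}t\Big).
\]
Hence $G\ge c^2(J_1+J_2)/2$. It follows that $|\Phi(z,w)|\lesssim|\Phi(w,z)|$, which is \eqref{Q}.
\end{proof}

\end{document}
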